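\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\erfc}{erfc}

\begin{document}

\title{The inviscid limit in bounded domains for tangentially analytic data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We justify the inviscid limit and the Prandtl expansion, with the optimal error $O(\sqrt\nu)$ in $L^\infty$, in bounded analytic domains of any dimension. The initial vorticity is assumed analytic only near the boundary and only in tangential directions. Finite regularity suffices in the normal direction, and the data need not satisfy the no-slip condition. The result applies in particular to every $C^4$ steady planar Euler flow without stagnation points on the boundary. The proof uses the Lagrangian coordinates of the Euler flow and maximal regularity for the Stokes problem.
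\end{abstract}

\tableofcontents

\section{Introduction}

Consider the Navier--Stokes equations with the no-slip condition,
\begin{equation}\label{NS}
\pt_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla P^\nu=\nu\Delta u^\nu,\qquad \dv u^\nu=0,\qquad u^\nu|_\Gamma=0,
\end{equation}
in a domain $\Omega$ with boundary $\Gamma$ and inward unit normal $n$. The inviscid limit problem asks whether $u^\nu$ converges, as $\nu\to0$, to the solution of the Euler equations
\begin{equation}\label{Euler}
\pt_tu^E+u^E\cdot\nabla u^E+\nabla P=0,\qquad \dv u^E=0,\qquad u^E\cdot n|_\Gamma=0,
\end{equation}
with the same initial velocity $u_0$. Prandtl's theory describes the difference by a profile $u^P(t,\sigma,\xi)$ tangent to $\Gamma$, where $\sigma\in\Gamma$ and $\sqrt\nu\,\xi$ is the distance to $\Gamma$. With $\bar u=u^E|_\Gamma$ and $D$ the covariant derivative of $\Gamma$, the profile solves
\begin{equation}\label{Prandtl}
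\begin{gathered}
\pt_tu^P+D_{\bar u+u^P}u^P+D_{u^P}\bar u-\Big(\int_0^\xi\dv_\Gamma(\bar u+u^P)\,d\xi'\Big)\pt_\xi u^P=\pt_\xi^2u^P,\\
u^P|_{\xi=0}=-\bar u,\qquad u^P|_{\xi=\infty}=0,\qquad u^P|_{t=0}=0 .
\end{gathered}
\end{equation}

Sammartino and Caflisch \cite{SC} justified this description for analytic data in a half-space. Bardos, Nguyen, Nguyen and Titi \cite{BNNT} obtained the inviscid limit in bounded planar domains, for data that vanish on $\Gamma$ and are analytic near $\Gamma$ in both variables. They record as unknown whether analyticity in the normal variable can be removed, as it can for the Prandtl equations \cite{LCS}. They also leave open the Prandtl expansion in their setting.

We answer both questions affirmatively, in every dimension. Throughout,
\begin{itemize}
\item $\Omega\subset\R^d$, $d\ge2$, is a bounded connected domain with real-analytic boundary, of arbitrary topology;
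\item $p$ is a fixed exponent with $4\le p<\infty$ and $p>d$.
\end{itemize}
We write $\rho$ for the signed distance to $\Gamma$, positive in $\Omega$, and $\pi$ for the nearest-point projection onto $\Gamma$. Both are analytic near $\Gamma$.

\subsection{Tangential analyticity}

Let $\omega_0=\curl u_0$ be the matrix $(\pt_iu_{0,j}-\pt_ju_{0,i})$. We ask that $\omega_0$ be analytic along the leaves of some foliation of a collar of $\Gamma$:
\begin{itemize}
\item[(A)] There is a map $X:\Gamma\times[0,\delta_0]\to\overline\Omega$, with $X(\sigma,0)=\sigma$ and $\pt_zX(\sigma,0)\cdot n(\sigma)>0$, such that
\[
\sigma\mapsto X(\sigma,\cdot)\in W^{4,p}(0,\delta_0)\quad\text{and}\quad\sigma\mapsto\omega_0(X(\sigma,\cdot))\in W^{3,p}(0,\delta_0)
\]
are real-analytic on $\Gamma$.
\end{itemize}
The basic choice is $X(\sigma,z)=\sigma+zn(\sigma)$. It allows, for example, $\omega_0=F(\rho)g$ near $\Gamma$, with $g$ analytic and $F\in C^3$ arbitrary.

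\subsection{Main results}

Set $u^P_\nu(t,x)=u^P(t,\pi(x),\rho(x)/\sqrt\nu)$ in a fixed small collar of $\Gamma$, and $u^P_\nu=0$ elsewhere.

\begin{theorem}\label{main}
Let $u_0\in W^{4,p}(\Omega)$ be divergence free and tangent to $\Gamma$, and assume {\rm(A)}. Put $\kappa=0$ if $u_0|_\Gamma=0$, and $\kappa=\frac12$ otherwise. There are $T,C,c>0$ and a solution $u^P$ of \eqref{Prandtl} on $[0,T]$ with $|u^P|\le Ce^{-c\xi}$, all independent of $\nu$, with the following property. For $0<\nu\le1$, the Leray--Hopf solution of \eqref{NS} with datum $u_0$ is unique on $[0,T]$, and for $0<t\le T$,
\begin{align}
\|u^\nu(t)-u^E(t)-u^P_\nu(t)\|_{L^\infty(\Omega)}&\le C\sqrt\nu,\label{expansion}\\
|\nabla u^\nu(t,x)|&\le Ct^{-\kappa}\big(1+\nu^{-1/2}e^{-c\rho(x)/\sqrt\nu}\big),\label{gradient}\\
\big\|\pt_nu^\nu(t)-\nu^{-1/2}\pt_\xi u^P(t,\cdot,0)\big\|_{L^\infty(\Gamma)}&\le Ct^{-\kappa}.\label{friction}
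\end{align}
In particular,
\begin{equation}\label{rate}
\sup_{0\le t\le T}\|u^\nu(t)-u^E(t)\|_{L^r(\Omega)}\le C\nu^{1/(2r)},\qquad1\le r<\infty .
\end{equation}
\end{theorem}

The rates are optimal. For $1<r<\infty$ and $t>0$, \eqref{expansion} gives
\[
\nu^{-1/(2r)}\|u^\nu(t)-u^E(t)\|_{L^r}\to\|u^P(t)\|_{L^r(\Gamma\times\R_+)},
\]
and the limit is positive whenever $\bar u(t)\not\equiv0$. Next, for smooth $\phi$ we have $\int_\Omega(u^\nu-u^E)\cdot\nabla\phi=0$, while
\[
\int_\Omega u_\nu^P\cdot\nabla\phi=\sqrt\nu\int_\Gamma\nabla_\Gamma\phi\cdot\int_0^\infty u^P\,d\xi+O(\nu).
\]
So the error in \eqref{expansion} is not $o(\sqrt\nu)$ unless the displacement velocity $\dv_\Gamma\int_0^\infty u^Pd\xi$ vanishes identically.

The freedom to choose the foliation gives a result in which no analyticity is assumed of the data.

\begin{theorem}\label{steady}
Let $d=2$, and let $u_0\in C^4(\overline\Omega)$ be a steady solution of \eqref{Euler} with no zero on $\Gamma$. Then {\rm(A)} holds. Hence the conclusions of Theorem \ref{main} hold with $u^E=u_0$.
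\end{theorem}

\subsection{Remarks}

Theorem \ref{main} covers the data of \cite[Theorem 1.1]{BNNT}. There $d=2$, $u_0\in H^5\subset W^{4,4}$ and $\kappa=0$. In a collar, the Fourier coefficients of $\omega_0$ with respect to arclength decay exponentially in $L^1_z$ and are bounded in $H^4_z$. By the Gagliardo--Nirenberg inequality they decay exponentially in $W^{3,4}_z$, which gives (A). Thus \eqref{gradient} and \eqref{rate} strengthen the boundary vorticity bound and the convergence proved there.

In a half-space, other proofs for analytic data are given in \cite{WWZ,NN}. Vorticity supported away from the boundary is treated in \cite{Mae,FTZ}, and data analytic only near the boundary in \cite{KVW,KVW2,FW,KNVW}. Some of these works admit data that depend on $\nu$ or are singular at the wall, which we do not consider. For curved boundaries, the closest results besides \cite{BNNT} are the Prandtl expansion of Wang and Wang \cite{WW} in a simply connected planar domain, and the inviscid limit outside a disk \cite{NN2}. In all of these results the data are analytic in the normal variable in an open collar; see also \cite{IKS} on conormal analyticity for the Euler equations. To our knowledge, normal analyticity has not previously been removed without symmetry or structural assumptions, even for a flat boundary. We also know of no earlier result for general bounded analytic domains in three dimensions.

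We do not settle the inviscid limit for arbitrary smooth data, and we do not prove that (A) is necessary for \eqref{expansion}. The instabilities found in \cite{Gr,GN} suggest that Sobolev regularity alone is not enough for the expansion. Concave layers, on the other hand, are stable in Gevrey classes \cite{GMM}.

The main difficulty is that the Euler equations do not preserve analyticity in a fixed direction. They do preserve analyticity in a Lagrangian label, as Constantin, Kukavica and Vicol \cite{CKV} showed without boundaries. We therefore write \eqref{NS} in the Lagrangian coordinates of the \emph{Euler} flow. The remaining velocity across the leaves is $O(\sqrt\nu)$, which is just small enough for viscosity to absorb the normal derivative in the transport term. The same balance underlies \cite{LCS}.

We measure analyticity by composing with a family of diffeomorphisms, following the parameter trick of \cite{Ang,EPS}. The treatment of the Euler equations as an ordinary differential equation comes from \cite{EM,BB}. Recovering a derivative from a decreasing radius of analyticity is classical; see \cite{SC}. Theorem \ref{steady} rests on a version of the analyticity of steady streamlines \cite{Nad,KN}, which we prove in the form needed.

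\section{Navier--Stokes equations near the boundary}

\subsection{Geodesic coordinates and tangential shifts}\label{sec-coord}

Put $\eps=\sqrt\nu$. Near $\Gamma$ write $x=\sigma+zn(\sigma)$, and let $\nabla_\sigma,\dv_\sigma$ be the operators of $\Gamma$ at fixed $z$. Tangent vectors are regarded as elements of $\R^d$.

Let $\cB$ be a Banach space of functions of the variables other than $\sigma$. We say that $f$ is \emph{analytic in $\cB$} if $\sigma\mapsto f(\sigma,\cdot)\in\cB$ is real-analytic. When $f$ depends on $\nu$, this always means that the Cauchy estimates are \emph{uniform in $\nu$}. The property is preserved by $\nabla_\sigma$ and by bounded multilinear maps.

We first extend $X$. Given a small $\epsilon_0>0$, choose a smooth $\vartheta(z)\in[0,1]$, equal to $1$ near $0$ and supported in $[0,\epsilon_0)$, with $|z\vartheta'|\le\epsilon_0$. Set $\Phi_0(x)=x+\vartheta(z)(X(\sigma,z)-x)$. Then
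\[
\nabla\Phi_0=I+\vartheta\,(\pt_zX(\sigma,0)-n)\otimes n+O(\epsilon_0)
\]
has positive determinant. Since $\Phi_0$ is the identity on $\Gamma$, degree theory shows that it is a $W^{4,p}$ diffeomorphism of $\overline\Omega$.

Fix $\delta>0$ such that the geodesic coordinates are valid for $z\le6\delta$ and $\Phi_0=X$ for $z\le5\delta$. One more smallness condition on $\delta$, depending only on $X$ and $p$, is imposed after Proposition \ref{heat}. For $j=1,\dots,4$, let $\chi_j(z)\in[0,1]$ be smooth, equal to $1$ for $z\le j\delta$ and to $0$ for $z\ge(j+1)\delta$. For small $a\in\R^d$ define
\[
\psi_a(\sigma)=\pi(\sigma+a),\qquad\Psi_a(\sigma,z)=(\psi_{\chi_4(z)a}(\sigma),z).
\]
Extended by the identity, $\Psi_a$ is a diffeomorphism of $\overline\Omega$. It depends analytically on $a$ in each $C^m$, and $\Psi_0$ is the identity.

\begin{lemma}\label{shift}
Suppose that $f\circ\psi_a=\sum_\alpha a^\alpha f_\alpha$ for small $a$, with $\|f_\alpha\|_{L^p(\Gamma;\cB)}\le CR^{|\alpha|}$. Then $f$ is analytic in $\cB$, with Cauchy estimates determined by $C$ and $R$. Conversely, if $f$ is analytic in $\cB$, such an expansion holds in $C^m(\Gamma;\cB)$ for each $m$.
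\end{lemma}

\begin{proof}
Let $P_\sigma$ be the orthogonal projection onto $T_\sigma\Gamma$. Since $f\circ\psi_a(\sigma)$ depends only on $\sigma+a$,
\begin{equation}\label{identity}
\nabla_\sigma(f\circ\psi_a)=P_\sigma\nabla_a(f\circ\psi_a)
\end{equation}
in the sense of distributions. Comparing coefficients, we see that the $f_\alpha$ obey geometric bounds in $W^{1,p}(\Gamma;\cB)\subset C(\Gamma;\cB)$. The first claim follows because $T_\sigma\Gamma\ni a\mapsto\psi_a(\sigma)$ is an analytic chart. The converse follows from the Cauchy estimates for $f\circ\pi$.
\end{proof}

If $f\in W^{m,p}(\Omega)$ is analytic in $W^{m,p}(0,5\delta)$, the Taylor coefficients of $f\circ\Psi_a$ are $f$ and $\chi_4^{|\alpha|}f_\alpha$, $\alpha\ne0$. They obey geometric bounds in $W^{m,p}(\Omega)$. Thus (A) implies that
\begin{equation}\label{data}
a\mapsto(\Phi_0\circ\Psi_a,\ \omega_0\circ\Phi_0\circ\Psi_a)\in W^{4,p}(\Omega)\times W^{3,p}(\Omega)\quad\text{is analytic near }0 .
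\end{equation}

\subsection{The Euler flow}

By \cite{BB}, the Euler equations have a unique local solution with $u^E$ and $\nabla P$ continuous in time with values in $W^{4,p}$. Its flow consists of volume-preserving $W^{4,p}$ diffeomorphisms of $\overline\Omega$. Define $\Phi$ and $U$ by
\[
\pt_t\Phi=u^E\circ\Phi=:U,\qquad\Phi(0)=\Phi_0 .
\]
For a map $\Theta$ with invertible Jacobian matrix, put $\nabla_\Theta=(\nabla\Theta)^{-T}\nabla$, and define $\dv_\Theta,\curl_\Theta,\Delta_\Theta$ accordingly.

\begin{lemma}\label{divcurl}
For $\Theta$ near $\Phi_0$ in $W^{4,p}(\Omega;\R^d)$, consider
\[
\mathcal D_\Theta g=\big(\curl_\Theta g,\ \dv_\Theta g,\ g\cdot\nabla\rho(\Theta)|_\Gamma,\ \mathcal I_\Theta g\big)
\]
as a map from $W^{4,p}$ to $W^{3,p}\times W^{3,p}\times W^{4-1/p,p}(\Gamma)\times L^2$. Here $\mathcal I_\Theta g$ is either {\rm(i)} the restriction of $g$ to a fixed ball in $\Omega$, or {\rm(ii)} the Leray projection of $(\nabla\Theta)^Tg$. Then $\mathcal D_\Theta$ has a bounded left inverse that depends analytically on $\Theta$.
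\end{lemma}

\begin{proof}
The spaces $W^{3,p}(\Omega)$ and $W^{4-1/p,p}(\Gamma)$ are Banach algebras and $\rho$ is analytic near $\Gamma$. Hence $\mathcal D_\Theta$ is analytic in $\Theta$.

Take $\Theta=\Phi_0$ and put $G=g\circ\Phi_0^{-1}$. The first three components determine $(\Delta G,\,G\cdot n|_\Gamma,\,(\curl G)n|_\Gamma)$ through a bounded linear map. This is the Hodge Laplacian with absolute boundary conditions, which is Fredholm on $W^{4,p}$ \cite{Sch}. So $\mathcal D_{\Phi_0}$ has a left inverse modulo an operator of finite rank.

It is also injective. If $\mathcal D_{\Phi_0}g=0$, then in case (i) $G$ is harmonic and vanishes on an open set. In case (ii) it is a divergence-free gradient tangent to $\Gamma$. In both cases $G=0$. Therefore $\mathcal D_{\Phi_0}$ has a bounded left inverse $S$, and $(S\mathcal D_\Theta)^{-1}S$ is the required operator.
\end{proof}

\begin{proposition}\label{flow}
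For some $T_0>0$, the map $a\mapsto\Phi\circ\Psi_a\in C^2([0,T_0];W^{4,p}(\Omega))$ is analytic near $0$.
\end{proposition}

\begin{proof}
Let $\Theta_a=\Phi_0\circ\Psi_a$. Use case (i) of Lemma \ref{divcurl}, with a ball on which $\Psi_a$ is the identity. Then $\mathcal D_{\Theta_a}(u_0\circ\Theta_a)$ has first component $\omega_0\circ\Theta_a$, and its other components do not depend on $a$. By \eqref{data}, $a\mapsto u_0\circ\Theta_a\in W^{4,p}$ is analytic.

Now let $\Theta(t)=\Phi(t)\circ\Psi_a$, so that $\ddot\Theta=-(\nabla P)\circ\Theta$. We have $\Delta P=-\operatorname{tr}((\nabla u^E)^2)$, and we may differentiate the identity $\rho(\Theta)|_\Gamma=0$ twice in time. In case (ii) this gives
\[
\mathcal D_\Theta\ddot\Theta=\big(0,\ \operatorname{tr}((\nabla_\Theta\dot\Theta)^2),\ -\nabla^2\rho(\Theta)(\dot\Theta,\dot\Theta),\ 0\big).
\]
Thus $\ddot\Theta=\mathcal G(\Theta,\dot\Theta)$ while $\Theta$ stays near $\Phi_0$, where $\mathcal G$ is an analytic map into $W^{4,p}$ that does not depend on $a$. The initial values $(\Theta_a,u_0\circ\Theta_a)$ are analytic in $a$. Uniqueness and analytic dependence for ordinary differential equations in Banach spaces finish the proof.
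\end{proof}

\subsection{Equations in Lagrangian coordinates}

The field $v=(u^\nu-u^E)\circ\Phi$ must solve
\begin{equation}\label{veq}
\begin{gathered}
\pt_tv+v\cdot\nabla_\Phi(U+v)+\nabla_\Phi q=\nu\Delta_\Phi(U+v),\qquad\dv_\Phi v=0,\\
v|_\Gamma=-U,\qquad v|_{t=0}=0 .
\end{gathered}
\end{equation}
In the collar, let $J$ be the Jacobian of $\Phi$ with respect to $d\sigma\,dz$. It is independent of $t$. Put
\[
k=J^{-1}\pt_\sigma\Phi:T_\sigma\Gamma\to\R^d,\qquad N=\nabla_\Phi z,\qquad h=\pt_z\Phi\cdot n(\Phi)|_{z=0}>0 .
\]
The range of $k$ is $N^\perp$, and $N=n(\Phi)/h$ at $z=0$. We decompose a vector as $v=kv^\sigma+J^{-1}v^z\pt_z\Phi$ with $v^\sigma\in T_\sigma\Gamma$, so that $v^z=JN\cdot v$. The chain rule and Piola's identity give
\begin{equation}\label{piola}
v\cdot\nabla_\Phi=J^{-1}(v^\sigma\cdot\nabla_\sigma+v^z\pt_z),\qquad\dv_\Phi v=J^{-1}(\dv_\sigma v^\sigma+\pt_zv^z).
\end{equation}

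We shall use Proposition \ref{flow} in two ways. First, let $c$ be one of $(\nabla\Phi)^{\pm1}$, $\nabla U$, $J^{\pm1}$, $k$, $N$, multiplied by $\chi_4$ if it is defined only in the collar. Then $c\circ\Psi_a$ is analytic in $a$ with values in $C^1_tW^{3,p}(\Omega)$. Second, by Lemma \ref{shift} at each time, these coefficients are analytic in $C^1_tC^2_z$ on $z\le4\delta$, and so is $U$.

\section{Near boundary analytic spaces}

\subsection{Analytic norms}

Let $\tau>0$ and $\lambda\ge1$, and set $T=1/\lambda$, with $T\le\min(T_0,\delta^2)$. In each application we first fix $\tau$, small in terms of the given coefficients, and then take $\lambda$ large. Constants may depend on $\tau$, but never on $\lambda$ or $\nu$.

Each space $\cX$ below is normed by Lebesgue norms in time of a function and of some of its derivatives. We write $\|f\|_{\cX;\gamma}$ when the weight $e^{-\gamma t}$ is inserted in these Lebesgue norms. Suppose that $f\circ\Psi_a=\sum_\alpha a^\alpha f_\alpha$ for $\max_i|a_i|<\tau/e$. Define
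\begin{equation}\label{norm}
[f]_{\cX,s}=\sum_\alpha(1+|\alpha|)^s\tau^{|\alpha|}\|f_\alpha\|_{\cX;\lambda|\alpha|},\qquad[f]_\cX=[f]_{\cX,0}.
\end{equation}
The functions with finite norm form a Banach space. For functions of $(t,\sigma,Y)$, where $Y\ge0$ and $\cX$ consists of functions of $(t,Y)$, we use $\psi_a$ in place of $\Psi_a$ and measure $f_\alpha$ in $C(\Gamma;\cX)$.

These norms obey three rules.

\emph{Products.} By the Cauchy product formula, a bound $\|fg\|_{\cX_3;\gamma+\gamma'}\le C\|f\|_{\cX_1;\gamma}\|g\|_{\cX_2;\gamma'}$ implies $[fg]_{\cX_3}\le C[f]_{\cX_1}[g]_{\cX_2}$.

\emph{Coefficients.} Suppose that $c\circ\Psi_a$ is analytic in $a$ with values in the multipliers of $\cX$. Then $[cf]_{\cX,s}\le C[f]_{\cX,s}$ for $|s|\le1$ and small $\tau$, because $(1+|\alpha+\alpha'|)^s\le(1+|\alpha|)^s(1+|\alpha'|)$.

\emph{Tangential derivatives.} By \eqref{identity}, $(\nabla_\sigma f)\circ\psi_a$ equals $\nabla_a(f\circ\psi_a)$ multiplied by a matrix analytic in $(a,\sigma)$. Since $e^{\lambda t}\le e$,
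\begin{equation}\label{tangential}
[\chi_3\nabla_\sigma f]_{\cX,s-1}\le C[f]_{\cX,s},\qquad0\le s\le1 .
\end{equation}
No cutoff is needed for functions of $(t,\sigma,Y)$.

The derivative lost in \eqref{tangential} is recovered by the next lemma, applied with $\gamma=\lambda|\alpha|$.

\begin{lemma}\label{time}
Let $\kappa\in\{0,\frac12\}$ and $f|_{t=0}=0$.

{\rm(a)} If $f$ takes values in a Banach space, $\gamma\ge0$ and $\Lambda=\gamma+\lambda$, then
\[
\Lambda\|t^\kappa e^{-\gamma t}f\|_{L^p(0,T)}+\Lambda^{1/p}\|e^{-\gamma t}f\|_{L^\infty(0,T)}\le C\|t^\kappa e^{-\gamma t}\pt_tf\|_{L^p(0,T)} .
\]

{\rm(b)} If $f=f(t,Y)$, $t\le1$, and $I$ is an interval of length at least $\sqrt t$, then
\[
\|f(t)\|_{L^p\cap L^\infty(I)}+t^\kappa\|\pt_Yf(t)\|_{L^p\cap L^\infty(I)}\le C\|s^\kappa(\pt_sf,\pt_Y^2f)\|_{L^p((0,t)\times I)} .
\]
\end{lemma}

\begin{proof}
(a) We may replace $\gamma$ by $\Lambda$ in the exponentials. With $g=t^\kappa e^{-\Lambda t}\|\pt_tf\|$,
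\[
e^{-\Lambda t}\|f(t)\|\le\int_0^te^{-\Lambda(t-s)}s^{-\kappa}g(s)\,ds .
\]
H\"older's inequality bounds this by $C\Lambda^{\kappa+1/p-1}\|g\|_{L^p}\le C\Lambda^{-1/p}\|g\|_{L^p}$. For the $L^p$ bound, multiply by $t^\kappa$ and split at $s=t/2$. On $s>t/2$ use Young's inequality. On $s<t/2$ use $e^{-\Lambda t/2}\le C/(\Lambda t)$ and Hardy's inequality, which applies since $\kappa<1-1/p$.

(b) Let $I'\subset I$ have length $\sqrt t$. For $p>3$, the parabolic Sobolev embedding in one space dimension bounds $f$ and $\pt_Yf$ pointwise by the $L^p$ norms of $f,\pt_tf,\pt_Y^2f$ \cite[Lemma II.3.3]{LSU}. Rescale it to $(t/2,t)\times I'$, and bound the $L^p$ norm of $f$ by integrating $\pt_sf$. On $I'$ we obtain
\[
|f(t)|+\sqrt t\,|\pt_Yf(t)|\le Ct^{1-\kappa-\frac3{2p}}\|s^\kappa(\pt_sf,\pt_Y^2f)\|_{L^p((0,t)\times I')} .
\]
As $\frac3{2p}<\frac12$, this gives the $L^\infty$ bounds. Summing $p$-th powers over a cover of $I$ gives the $L^p$ bounds.
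\end{proof}

Estimate (b) involves only times $s\le t$, so it remains true with the weights $e^{-\gamma t}$ on the left and $e^{-\gamma s}$ on the right. Likewise, an inequality between $L^p$ norms in time that holds on every interval $(0,t)$, $t\le T$, remains true with the weight $e^{-\gamma t}$. Indeed, $e^{-p\gamma t}$ is a positive superposition of indicator functions of such intervals.

\begin{lemma}\label{inversion}
Let $L_a=\sum a^\alpha L_\alpha:\cX_1\to\cX_2$, with $L_0$ invertible. Assume that $\|L_0^{-1}\|\le C_0$ and $\|L_\alpha\|\le C_0R^{|\alpha|}$ for all weights $e^{-\gamma t}$, $\gamma\ge0$. Let $\tau$ be small in terms of $C_0$ and $R$. Then $L_a$ is invertible for $\max_i|a_i|<\tau/e$, and the coefficients $x_\alpha$ of $L_a^{-1}\sum a^\alpha f_\alpha$ satisfy
\[
\sum\tau^{|\alpha|}\|x_\alpha\|_{\cX_1;\lambda|\alpha|}\le2C_0\sum\tau^{|\alpha|}\|f_\alpha\|_{\cX_2;\lambda|\alpha|} .
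\]
\end{lemma}

\begin{proof}
Choose $\tau$ so that $C_0^2\sum_{\alpha\ne0}(R\tau)^{|\alpha|}\le\frac12$. Invertibility follows from a Neumann series. The coefficients are determined by
\[
L_0x_\alpha=f_\alpha-\sum_{0\ne\alpha'\le\alpha}L_{\alpha'}x_{\alpha-\alpha'} .
\]
Use $e^{-\lambda|\alpha|t}\le e^{-\lambda|\alpha-\alpha'|t}$, sum over $|\alpha|\le m$, absorb the last term, and let $m\to\infty$.
\end{proof}

We use the following maximal regularity result. Let $A$ be the Stokes operator on divergence-free fields in $L^p(\Omega)$, or $1-\pt_Y^2$ in $L^p(\R_+)$, with Dirichlet conditions. The solution of $f'+Af=g$, $f(0)=0$, satisfies
\begin{equation}\label{MR}
\|t^\kappa f'\|_{L^p(\R_+;L^p)}+\|t^\kappa f\|_{L^p(\R_+;W^{2,p})}\le C\|t^\kappa g\|_{L^p(\R_+;L^p)},\qquad0\le\kappa<1-\tfrac1p .
\end{equation}
See \cite{GS,LSU} for $\kappa=0$, and \cite{PS} for the passage to power weights.

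\subsection{Heat estimates on the half-line}

For functions on $(0,T)\times\R_+$, set
\[
\|f\|_{F_1}=\|e^Yf\|_{L^p_{t,Y}},\qquad\|f\|_{F_2}=\sup_{Y_0\ge0}\|t^\kappa\operatorname{sech}(Y-Y_0)f\|_{L^p_{t,Y}} .
\]
Let $E_i$ consist of the functions vanishing at $t=0$ and at $Y=0$, with norm $\|\pt_tf\|_{F_i}+\sum_{j\le2}\|\pt_Y^jf\|_{F_i}$.

The $F_2$ norm is equivalent to $\sup_{j\ge0}\|t^\kappa f\|_{L^p((0,T)\times(j,j+1))}$. So $f\in F_2$ if $t^\kappa f$ lies in $L^p_{t,Y}$ or in $L^p_tL^\infty_Y$. With $Y=z/\eps$,
\begin{equation}\label{uloc}
\|t^\kappa f\|_{L^p((0,T)\times\{z<4\delta\},\,dt\,dz)}\le C\|f\|_{F_2}.
\end{equation}
The average $\mathsf Af=Y^{-1}\int_0^Yf$ is bounded on $F_2$, by Hardy's inequality for $j=0$ and Minkowski's inequality for $j\ge1$.

\begin{proposition}\label{heat}
There is $\eta>0$, depending only on $p$ and the range of $h(0,\cdot)$, with the following property. Let $\mathsf a$ be analytic in $L^\infty_{t,Y}$, with $|\mathsf a-h(0,\sigma)^{-2}|\le\eta$. For $i=1,2$, small $\tau$ and large $\lambda$, the problem $(\pt_t-\mathsf a\pt_Y^2)f=g$ is uniquely solvable in $E_i$, and
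\[
\lambda\big([f]_{F_i}+[\nabla_\sigma f]_{F_i}\big)+\lambda^{1/2}[\pt_Yf]_{F_i}\le C[f]_{E_i}\le C[g]_{F_i}.
\]
\end{proposition}

\begin{proof}
Fix $\sigma$ and first take $\mathsf a=h(0,\sigma)^{-2}$. Conjugation by $e^Y$ or by $\operatorname{sech}(Y-Y_0)$ adds terms of order at most one, with uniformly bounded coefficients. By Lemma \ref{time}(a) and interpolation, these terms have relative size $O(\lambda^{-1/2})$. Hence \eqref{MR} gives a bounded inverse $F_i\to E_i$, with every weight $e^{-\gamma t}$. This persists for general $\mathsf a$ if $\eta$ is small.

Lemma \ref{inversion}, with $L_a=\pt_t-(\mathsf a\circ\psi_a)\pt_Y^2$, now gives the second inequality. The first follows from Lemma \ref{time}(a), \eqref{tangential} and interpolation.
\end{proof}

We require $\delta$ to be so small that $\big||N(0,\sigma,z)|^2-h(0,\sigma)^{-2}\big|\le\eta/2$ for $z\le4\delta$.

\subsection{Stokes estimates in $\Omega$}

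Let $Z$ range over the identity and the components of $\chi_3\nabla_\sigma$ and $(1-\chi_2)\nabla$. Define
\[
\|f\|_{\cH^m}=\sum_Z\|Zf\|_{W^{m,p}(\Omega)},\qquad\cH=\cH^0 .
\]
Thus $\cH$ controls all first derivatives outside $\{z<3\delta\}$, and only tangential ones in $\{z<2\delta\}$. Set
\[
\|f\|_\FF=\|t^\kappa f\|_{L^p(0,T;\cH)},\qquad\|w\|_\EE=\|\pt_tw\|_\FF+\nu\|t^\kappa w\|_{L^p(0,T;\cH^2)},
\]
where elements of $\EE$ vanish at $t=0$ and on $\Gamma$. Composition with $\Psi_a$ preserves these spaces. Functions in $W^{2,p}\subset C^1$ are multipliers of $\cH$, and functions in $W^{3,p}$ are multipliers of $\cH^2$.

\begin{proposition}\label{stokes}
For small $\tau$ and large $\lambda$, the problem
\begin{equation}\label{linear}
\pt_tw-\nu\Delta_\Phi w+\nabla_\Phi q=f,\qquad\dv_\Phi w=0,
\end{equation}
has a unique solution $(w,\nabla q)\in\EE\times\FF$, and $[w]_\EE+[\nabla q]_\FF\le C[f]_\FF$.
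\end{proposition}

\begin{proof}
Let $K_\Theta=\nabla\Theta/\det\nabla\Theta$. By Piola's identity, $\dv_\Theta(K_\Theta W)=0$ if and only if $\dv W=0$. On the fixed space of pairs $x=(W,\nabla q)\in\EE\times\FF$ with $\dv W=0$, define
\[
L[\Theta]x=\pt_t(K_\Theta W)-\nu\Delta_\Theta(K_\Theta W)+(\nabla\Theta)^{-T}\nabla q\in\FF .
\]

\emph{Step 1: $L[\Phi_0]$ is invertible, uniformly in $\nu$ and $T$.} Let $\|\cdot\|_0$ denote the norms above with only $Z=1$ retained. The change of variables $\Phi_0$ turns $L[\Phi_0]x=f$ into the usual Stokes problem. After rescaling time by $\nu$, \eqref{MR} gives a unique solution, with $\|x\|_0\le C\|f\|_0$.

Let $\Xi_s$ be the flow of one of the vector fields $Z$; it preserves $\overline\Omega$. The pair
\[
x_s=\big(K_{\Xi_s}^{-1}W\circ\Xi_s,\ \nabla(q\circ\Xi_s)\big)
\]
satisfies the same constraints as $x$, and $L[\Phi_0\circ\Xi_s]x_s=f\circ\Xi_s$. For the norms $\|\cdot\|_0$,
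\[
\|L[\Phi_0\circ\Xi_s]-L[\Phi_0]\|\le C\|\Phi_0\circ\Xi_s-\Phi_0\|_{W^{3,p}}\le C|s| .
\]
Therefore $\|x_s-x\|_0\le C|s|\,\|f\|_\FF$. In the sense of distributions, $\pt_sx_s|_{s=0}$ equals $Zx$ plus a smooth matrix times $x$. Hence $\|Zx\|_0\le C\|f\|_\FF$. These bounds hold on every interval $(0,t)$, and so with every weight $e^{-\gamma t}$.

\emph{Step 2: perturbation.} The multiplier properties and Lemma \ref{time}(a) give $\|L[\Phi]-L[\Phi_0]\|\le CT$. So $L[\Phi]$ is uniformly invertible for large $\lambda$. By Proposition \ref{flow}, the family $L_a=L[\Phi\circ\Psi_a]$ satisfies the hypotheses of Lemma \ref{inversion}, uniformly in $\nu$ and $\lambda$. If $(w,q)$ solves \eqref{linear}, then
\[
L_a\big(K_{\Phi\circ\Psi_a}^{-1}\,w\circ\Psi_a,\ \nabla(q\circ\Psi_a)\big)=f\circ\Psi_a .
\]
Apply that lemma, and multiply the two components by the analytic families $K_{\Phi\circ\Psi_a}$ and $(\nabla\Psi_a)^{-T}$.
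\end{proof}

\subsection{Bilinear estimates}

Set $\|c\|_\cM=\|c\|_\cH+\sum_Z\sup_{z<3\delta}\|Zc\|_{L^p(\Gamma)}$. Then
\begin{equation}\label{product}
\|cf\|_\cH\le C\|c\|_\cM\|f\|_\cH .
\end{equation}
Indeed, $c$ is bounded, by Sobolev embedding on $\Gamma$ for $z<3\delta$ and in $\R^d$ elsewhere. For the term $(Zc)f$, use $f\in L^p_zL^\infty_\sigma$ for $z<3\delta$ and $f\in L^\infty$ elsewhere.

For $0<r\le1$ we also have
\begin{equation}\label{trace}
\|c\|_\cM\le C\big(r^{-1/p}\|c\|_\cH+r^{1-1/p}\|\chi_3\pt_zc\|_\cH\big).
\end{equation}
This is the one-dimensional Sobolev inequality in $z$ applied to $Zc$, since the commutator $[\pt_z,Z]c$ is bounded by $C(|\pt_zc|+|\nabla_\sigma c|)$.

\begin{lemma}\label{bilinear}
For $w,w'\in\EE$,
\begin{gather}
\lambda[w]_{\FF,1}+\lambda^{1/2}[\eps\nabla w]_\FF+[w]_{L^\infty_t\cH,1/p}+[\eps w]_{L^\infty_t\cM}\le C[w]_\EE,\label{gain}\\
\sup_t\big(\|w(t)\|_\cH+\eps t^\kappa\|w(t)\|_{\cH^1}\big)\le C\|w\|_\EE .\label{interior}
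\end{gather}
If moreover $\dv_\Phi w=0$, then
\begin{equation}\label{quadratic}
[\eps w\cdot\nabla_\Phi w']_\FF\le C\lambda^{-1/2}[w]_\EE[w']_\EE .
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{time}(a) bounds the first and third terms of \eqref{gain}. The second follows from $\|f\|_{\cH^1}^2\le C\|f\|_\cH\|f\|_{\cH^2}$ and $(\nabla w)\circ\Psi_a=(\nabla\Psi_a)^{-T}\nabla(w\circ\Psi_a)$. For the fourth, apply Lemma \ref{time}(b) to $Zw_\alpha$ in the variable $z/\eps$, and integrate in $\sigma$. The change of variable costs only $\eps^{-1/p}$. For \eqref{interior}, extend $Zw$ to $\R^d$ and use the $L^p$ part of Lemma \ref{time}(b) in each variable $x_i/\eps$.

Now suppose $\dv_\Phi w=0$, so that $\pt_zw^z=-\dv_\sigma w^\sigma$. On $z\le4\delta$, the derivative $\pt_z$ commutes with composition by $\Psi_a$. Apply \eqref{trace} to $(\chi_3w^z)_\alpha$ with $r=(1+|\alpha|)^{-1}$. By \eqref{tangential},
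\[
[\chi_3w^z]_{L^\infty_t\cM}\le C[w]_{L^\infty_t\cH,1/p}+C[\chi_3\nabla_\sigma w]_{L^\infty_t\cH,1/p-1}\le C[w]_\EE .
\]
Using \eqref{piola}, write
\[
\eps w\cdot\nabla_\Phi w'=J^{-1}(\eps\chi_4 w^\sigma)\cdot(\chi_3\nabla_\sigma w')+J^{-1}(\chi_3w^z)(\eps\chi_4\pt_zw')+\big((1-\chi_3)w\big)\cdot(\eps\nabla_\Phi w').
\]
In each product, the first factor has $[\,\cdot\,]_{L^\infty_t\cM}\le C[w]_\EE$ and the second has $[\,\cdot\,]_\FF\le C\lambda^{-1/2}[w']_\EE$. Conclude by \eqref{product}.
\end{proof}

\section{The boundary layer}

\subsection{Prandtl equations in Lagrangian coordinates}

In this subsection $\Phi,U,J,k,N$ are evaluated at $z=0$. For a field $B(t,\sigma,Y)\in T_\sigma\Gamma$, put
\[
b=kB,\qquad M=\int_0^YB\,dY',\qquad\beta=\beta[B]=-\dv_\sigma M .
\]
We seek $B$ and a scalar $\ell$ such that $b|_{Y=0}=-U$, $b|_{t=0}=0$, and
\begin{equation}\label{beq}
\pt_tb+J^{-1}\big(B\cdot\nabla_\sigma(U+b)+\beta\pt_Yb\big)-h^{-2}\pt_Y^2b=\ell N .
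\end{equation}
Define $Q(B)\in T_\sigma\Gamma$ and $\ell$ by
\[
(\pt_tk)B+J^{-1}B\cdot\nabla_\sigma(U+kB)=kQ(B)+\ell N .
\]
Both are linear combinations of $B$, $B\otimes B$ and $B\otimes\nabla_\sigma B$, with coefficients analytic in $L^\infty_t$. The problem becomes
\begin{equation}\label{Beq}
(\pt_t-h^{-2}\pt_Y^2)B=-J^{-1}\beta[B]\pt_YB-Q(B),\qquad B|_{Y=0}=-U^\sigma,\qquad B|_{t=0}=0 .
\end{equation}

\begin{proposition}\label{layer}
Problem \eqref{Beq} has a solution on some interval $[0,T_1]$ such that
\begin{itemize}
\item[\rm(a)] $e^YB$, $t^\kappa e^Y\pt_YB$ and $e^{Y/2}Y\pt_YB$ are analytic in $L^\infty_{t,Y}$;
\item[\rm(b)] $Y\pt_tB$, $Y\pt_Y^2B$ and $\pt_tM$ are analytic in $F_2$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $B=B^0+B^1$, where
\[
B^0=-U^\sigma(t,\sigma)\erfc\Big(\frac{h(0,\sigma)Y}{2\sqrt t}\Big).
\]
The error function factor is annihilated by $\pt_t-h(0,\sigma)^{-2}\pt_Y^2$. Also $h(t,\sigma)-h(0,\sigma)=O(t)$, and $U^\sigma=O(t)$ if $\kappa=0$. It follows that
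\begin{equation}\label{gauss}
B^0,\quad Y\pt_YB^0,\quad t^\kappa\pt_YB^0,\quad t^{2\kappa}\pt_tB^0,\quad t^{2\kappa}\pt_Y^2B^0,\quad(\pt_t-h^{-2}\pt_Y^2)B^0
\end{equation}
are all $O(e^{-cY^2/t})$. These bounds persist in a complex neighborhood of $\Gamma$, where $h(0,\sigma)$ stays close to the positive axis. So the functions \eqref{gauss}, multiplied by $e^{cY^2/t}$, are analytic in $L^\infty_{t,Y}$.

The remainder has zero initial and boundary values and solves
\[
(\pt_t-h^{-2}\pt_Y^2)B^1=g+\mathcal LB^1+\mathcal Q(B^1,B^1),
\]
where we have sorted the terms by their degree in $B^1$. For any $B'$,
\[
\beta[B']\,\pt_YB^0=-\mathsf A(\dv_\sigma B')\,Y\pt_YB^0 .
\]
With \eqref{gauss}, Hardy's inequality and the boundedness of $\beta[B^0]$, this gives $[g]_{F_1}\le C$ and
\[
[\mathcal LB^1]_{F_1}\le C\big([B^1]_{F_1}+[\nabla_\sigma B^1]_{F_1}+[\pt_YB^1]_{F_1}\big)\le C\lambda^{-1/2}[B^1]_{E_1}.
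\]
Lemma \ref{time}(b), used with exponent $0$ on unit intervals, and H\"older's inequality give
\[
[B']_{L^\infty_{t,Y}}+[e^Y\pt_YB']_{L^\infty_tL^p_Y}\le C[B']_{E_1},\qquad[\beta[B']]_{L^p_tL^\infty_Y}\le C[\nabla_\sigma B']_{F_1}.
\]
Hence $[\mathcal Q(B',B'')]_{F_1}\le C\lambda^{-1}[B']_{E_1}[B'']_{E_1}$.

The solution operator of Proposition \ref{heat} is scalar and acts at fixed $\sigma$, so it preserves tangency. For large $\lambda$, the contraction principle yields a tangent solution with $[B^1]_{E_1}\le C$. By Lemma \ref{shift}, $B^1$ is analytic in $E_1$. Together with Lemma \ref{time}(b), this gives (a) and (b) for $B^1$. For $B^0$ they follow from \eqref{gauss} and $t^{1/2-2\kappa}\le t^{-\kappa}$.
\end{proof}

Define $u^P$ by
\begin{equation}\label{uP}
u^P\big(t,\Phi(t,\sigma,0),h(t,\sigma)Y\big)=b(t,\sigma,Y).
\end{equation}
By (a),
\begin{equation}\label{decay}
|u^P|+|\nabla_\Gamma u^P|+\xi|\pt_\xi u^P|\le Ce^{-c\xi}.
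\end{equation}
The surface Jacobian of $\Phi|_\Gamma$ is $J/h$, so $\pt_th=-h\,(\dv_\Gamma\bar u)\circ\Phi$. Regard $h$ as a function of the image point. The chain rule and Piola's identity on $\Gamma$ give
\begin{align*}
\pt_tb&=\big(\pt_t+\bar u\cdot\nabla_\Gamma-\xi(\dv_\Gamma\bar u)\pt_\xi\big)u^P,\\
J^{-1}B\cdot\nabla_\sigma&=u^P\cdot\nabla_\Gamma+\xi(u^P\cdot\nabla_\Gamma\log h)\pt_\xi,\\
J^{-1}\beta\pt_Y&=-\Big(\int_0^\xi\dv_\Gamma u^P\,d\xi'+\xi\,u^P\cdot\nabla_\Gamma\log h\Big)\pt_\xi .
\end{align*}
The terms containing $\log h$ cancel, and the tangential part of \eqref{beq} is \eqref{Prandtl}.

\subsection{The approximate solution}

From now on, profiles are evaluated at $Y=z/\eps$, and coefficients again depend on $z$. Define $v^b$ and $q^b$ by
\[
(v^b)^\sigma=\pt_z(\eps\chi_1M),\qquad(v^b)^z=\eps\chi_1\beta,\qquad q^b=\eps\chi_1\int_Y^\infty\ell\,dY' .
\]
Then $\dv_\Phi v^b=0$ by \eqref{piola}, $v^b|_\Gamma=-U$, and $v^b(t)\to0$ in $L^2$ as $t\to0$. Explicitly,
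\begin{equation}\label{vb}
v^b=\chi_1kB+\eps m,\qquad m=\chi_1'kM+\chi_1\beta J^{-1}\pt_z\Phi .
\end{equation}
Proposition \ref{layer}(a) shows that
\begin{equation}\label{vbbounds}
v^b,\quad z\pt_zv^b,\quad\eps^{-1}(v^b)^z\quad\text{are analytic in $L^\infty_{t,z}$ and supported in $z\le2\delta$.}
\end{equation}

\begin{lemma}\label{residual}
Let $R=\pt_tv^b+v^b\cdot\nabla_\Phi(U+v^b)+\nabla_\Phi q^b-\nu\Delta_\Phi v^b$. Then $R/\eps$ is supported in $z\le2\delta$ and is analytic in $F_2$.
\end{lemma}

\begin{proof}
The operator $\Delta_\Phi-|N|^2\pt_z^2$ contains at most one $z$-derivative in each term. By \eqref{piola} and \eqref{vb}, we have $R=\chi_1R_0+\eps R_1$ with
\[
R_0=\pt_t(kB)+J^{-1}\big(B\cdot\nabla_\sigma(U+\chi_1kB)+\chi_1\beta k\pt_YB\big)-|N|^2k\pt_Y^2B-\ell N .
\]
Each term of $R_1$ is a coefficient analytic in $L^\infty_{t,z}$, multiplied by one of the following:
\begin{itemize}
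\item one or two factors among $B$, $M$, $\int_Y^\infty\ell$ and their $\sigma$-derivatives;
\item $\pt_YB$, $\pt_tM$, or a $\sigma$-derivative of one of these.
\end{itemize}
Here at most two $z$-derivatives fall on $k$ or $J^{-1}\pt_z\Phi$. By Proposition \ref{layer}, $R_1$ is analytic in $F_2$.

If the coefficients of $R_0$ are frozen at $z=0$, then $R_0$ vanishes by \eqref{beq}. We may therefore replace each coefficient $c$ by $c-c|_{z=0}=\eps Y\tilde c$, where $\tilde c$ is analytic in $L^\infty_{t,z}$. Thus $R_0/\eps$ is a combination of $Y\pt_tB$, $Y\pt_Y^2B$, $Y\beta\pt_YB$, $YB$, $YB\otimes B$ and $YB\otimes\nabla_\sigma B$. Each of these is analytic in $F_2$.
\end{proof}

\section{Nonlinear analysis}

We look for a solution of \eqref{veq} of the form $v=v^b+\eps w$, with pressure $q^b+\eps q$. Then $w$ has zero initial and boundary values, $\dv_\Phi w=0$, and
\begin{equation}\label{weq}
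\pt_tw-\nu\Delta_\Phi w+\nabla_\Phi q=f-\mathcal Tw-\eps w\cdot\nabla_\Phi w,\qquad f=\eps\Delta_\Phi U-R/\eps .
\end{equation}
By \eqref{piola}, the linear term is
\begin{equation}\label{Tw}
\mathcal Tw=w\cdot\nabla_\Phi U+J^{-1}\Big((v^b)^\sigma\cdot\nabla_\sigma w+\frac{(v^b)^z}\eps\,\eps\pt_zw+w^\sigma\cdot\nabla_\sigma v^b+\frac{w^z}z\,z\pt_zv^b\Big),
\end{equation}
and
\begin{equation}\label{hardy}
\frac{w^z}z=-\frac1z\int_0^z\dv_\sigma w^\sigma\,dz'=-\mathsf A(\dv_\sigma w^\sigma).
\end{equation}
Theorem \ref{main} will follow from the next statement.

\begin{proposition}\label{key}
There are $T,C>0$ such that, for $0<\nu\le1$, equation \eqref{weq} has a solution $w\in\EE$ with
\[
\|w(t)\|_{L^\infty(\Omega)}+\eps t^\kappa\|\nabla w(t)\|_{L^\infty(\Omega)}\le C,\qquad0<t\le T .
\]
\end{proposition}

\subsection{Global Sobolev-analytic bounds}

Fix $\tau$ small in terms of the Euler flow and the layer, and let $T\le T_1$. Proposition \ref{flow}, Lemma \ref{residual} and \eqref{uloc} give $[f]_\FF\le C$.

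The space $\cH$ involves no normal derivative in $z\le2\delta$, so the functions in \eqref{vbbounds} are analytic multipliers of $\FF$. By \eqref{tangential}, Hardy's inequality in \eqref{hardy}, and \eqref{gain},
\[
[\mathcal Tw]_\FF\le C\big([w]_{\FF,1}+[\eps\nabla w]_\FF\big)\le C\lambda^{-1/2}[w]_\EE .
\]
Let $\mathcal S(w)$ be the solution of \eqref{linear} whose source is the right side of \eqref{weq}. For $\dv_\Phi w=\dv_\Phi w'=0$, Proposition \ref{stokes} and \eqref{quadratic} give
\begin{align*}
[\mathcal S(w)]_\EE&\le C_1+C\lambda^{-1/2}\big([w]_\EE+[w]_\EE^2\big),\\
[\mathcal S(w)-\mathcal S(w')]_\EE&\le C\lambda^{-1/2}\big(1+[w]_\EE+[w']_\EE\big)[w-w']_\EE .
\end{align*}
For $\lambda$ large, independently of $\nu$, the map $\mathcal S$ is a contraction on the ball of radius $2C_1$. We obtain a solution with
\begin{equation}\label{global}
[w]_\EE+[\nabla q]_\FF\le C .
\end{equation}
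Outside $\{z<3\delta\}$, the bound of Proposition \ref{key} now follows from \eqref{interior} and Sobolev embedding.

\subsection{Pointwise bounds near the boundary}

Near $\Gamma$, \eqref{global} gives pointwise bounds only with a loss of $\eps^{-1/p}$. We remove this loss using a heat equation for the tangential velocity. We work on $z\le4\delta$.

By \eqref{global}, Fubini's theorem and Lemma \ref{shift}, $t^\kappa(\pt_tw,\nu\pt_z^2w,\nabla q)$ is analytic in $L^p_{t,z}$. By Lemma \ref{time}(b), $w$ is then analytic in $L^\infty_tL^p_z$, and
\begin{equation}\label{known}
\eps^{1/p}w,\qquad\eps^{1+1/p}t^\kappa\pt_zw,\qquad w^z\qquad\text{are analytic in }L^\infty_{t,z}.
\end{equation}
For $w^z$ we used \eqref{hardy}. Since $\pt_z\nabla_\sigma q=\nabla_\sigma\pt_zq$, the function $t^\kappa\nabla_\sigma q$ is analytic in $L^p_tW^{1,p}_z\subset L^p_tL^\infty_z$.

Write $g\equiv g'$ if $g-g'$, extended by zero, is analytic in $F_2$ as a function of $(t,\sigma,Y)$. By the preceding bounds and Lemma \ref{residual}, the functions
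\begin{equation}\label{harmless}
f,\quad\nabla_\sigma q,\quad w^z,\quad\eps w,\quad\eps\pt_zw^z,\quad\nu\pt_zw,\quad\eps w^\sigma\cdot\nabla_\sigma w
\end{equation}
and their $\sigma$-derivatives are all $\equiv0$.

Let $\Pi$ be the orthogonal projection onto $N^\perp$, and put $\varpi=\chi_3\Pi w$. Since $w=\Pi w+w^zN/(J|N|^2)$,
\[
\chi_3w\equiv\varpi,\qquad\chi_3\nabla_\sigma w\equiv\nabla_\sigma\varpi,\qquad\chi_3\eps\pt_zw\equiv\pt_Y\varpi .
\]
Apply $\chi_3\Pi$ to \eqref{weq}. The derivative $\pt_zq$ drops out because $\Pi N=0$. By \eqref{harmless},
\[
\nu\chi_3\Pi\Delta_\Phi w\equiv|N|^2\pt_Y^2\varpi,\qquad\chi_3\,\eps w\cdot\nabla_\Phi w\equiv J^{-1}w^z\pt_Y\varpi .
\]
We treat $w^z$ as a given coefficient in the last term, as \eqref{known} allows. Using \eqref{Tw}, \eqref{hardy} and $\chi_3=1$ on $z\le2\delta$, we arrive at
\[
(\pt_t-\mathsf a\pt_Y^2)\varpi=g+c_1\varpi+c_2\nabla_\sigma\varpi+c_3\pt_Y\varpi+c_4\mathsf A(c_5\varpi+c_6\nabla_\sigma\varpi).
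\]
Here $\mathsf a=|N|^2(t,\sigma,\min(\eps Y,4\delta))$, the $c_i$ are analytic in $L^\infty_{t,Y}$, and $g$ is analytic in $F_2$.

Choose a new, smaller $\tau$, and then a larger $\lambda$, both independent of $\nu$. Our choice of $\delta$ ensures that $\mathsf a$ satisfies the hypothesis of Proposition \ref{heat} on the shorter time interval. The quantity $[\varpi]_{E_2}$ is finite, because $\eps^{1/p}\varpi$ is analytic in $E_2$. Proposition \ref{heat} gives
\[
[\varpi]_{E_2}\le C+C\lambda^{-1/2}[\varpi]_{E_2},
\]
so $[\varpi]_{E_2}\le C$. By Lemma \ref{time}(b) on unit intervals, $\varpi$ and $t^\kappa\pt_Y\varpi$ are analytic in $L^\infty_{t,Y}$. By \eqref{known}, so are $w^z$ and $\eps\pt_zw^z=-\eps\dv_\sigma w^\sigma$. Therefore $w$, $\nabla_\sigma w$ and $\eps t^\kappa\pt_zw$ are uniformly bounded on $z\le3\delta$. This proves Proposition \ref{key}. \qed

\subsection{Proof of Theorem \ref{main}}

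Define $u^\nu$ by
\begin{equation}\label{final}
u^\nu\circ\Phi=U+\chi_1kB+\eps(m+w).
\end{equation}
It is bounded, it is a strong solution of \eqref{NS} for $t>0$, and it tends to $u_0$ in $L^2$ as $t\to0$. It therefore satisfies the energy equality and is a Leray--Hopf solution. A bounded Leray--Hopf solution coincides with every Leray--Hopf solution having the same datum \cite{Ser,Mas}. This proves uniqueness.

At a point $y=\Phi(t,\sigma,z)$ near $\Gamma$, we have $\pi(y)=\Phi(t,\sigma,0)+O(z)$ and $\rho(y)=hz(1+O(z))$. By \eqref{uP}, \eqref{decay} and Proposition \ref{layer}(a),
\[
|u^P_\nu(t,y)-\chi_1kB|\le Cze^{-cz/\eps}\le C\eps .
\]
Away from $\Gamma$ both terms are exponentially small. Since $m$ and $w$ are bounded, \eqref{expansion} follows, and so does \eqref{rate}.

Differentiating \eqref{final} and using Propositions \ref{layer} and \ref{key}, we find
\[
\nabla(u^\nu\circ\Phi)=\eps^{-1}\chi_1k\,\pt_YB\otimes\nabla z+O(t^{-\kappa}).
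\]
This gives \eqref{gradient}. On $\Gamma$ we have $\pt_z(u^\nu\circ\Phi)=h\,(\pt_nu^\nu)\circ\Phi$, because $u^\nu|_\Gamma=0$, and $k\pt_YB=h\,\pt_\xi u^P$. This gives \eqref{friction}. \qed

\subsection{Proof of Theorem \ref{steady}}

We work near one component of $\Gamma$, parametrized by arclength $\sigma$. There $u_0=\pm\nabla^\perp\phi$ with $\phi\in C^5$ and $\phi|_{z=0}=0$. Since $u_0$ has no zero on $\Gamma$, we may choose the sign so that $\pt_z\phi>0$. For small $s\ge0$, the streamline $\{\phi=s\}$ is a closed graph $z=H(\sigma,s)$, with $H\in C^5$, $H(\sigma,0)=0$ and $H_s>0$. The vorticity is constant on streamlines, so $\Delta\phi=F(\phi)$ with $F\in C^3$.

Substituting $\phi_z=1/H_s$ and $\phi_\sigma=-H_\sigma/H_s$, we obtain a quasilinear elliptic equation
\[
\mathcal E(\sigma,H,\nabla H,\nabla^2H)=F(s),
\]
where $\mathcal E$ is analytic in its arguments. Restrict it to a strip $0\le s\le s_0$. If $s_0$ is small, the linearization at $H$ obeys the maximum principle for narrow domains. By Schauder theory, it is then an isomorphism from the $C^{4,1/2}$ functions with zero boundary values onto $C^{2,1/2}$.

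Let $\chi(s)$ be smooth, equal to $1$ on $[0,s_0/2]$ and to $0$ near $s_0$. For $a\in\R$, set $H^a(\sigma,s)=H(\sigma+a\chi(s),s)$. This function has the same boundary values as $H$. It solves the equation obtained by replacing $\sigma$ by $\sigma+a\chi$ and $\pt_s$ by $\pt_s-a\chi'\pt_\sigma$, with the same right side $F(s)$. The new equation depends analytically on $(a,H^a)\in\R\times C^{4,1/2}$.

The map $a\mapsto H^a\in C^{4,1/2}$ is continuous. By the analytic implicit function theorem and its uniqueness statement, it is analytic near $0$. Hence $\sigma\mapsto H(\sigma,\cdot)\in C^4([0,s_0/2])$ is analytic. Take $X(\sigma,s)=\sigma+H(\sigma,s)n(\sigma)$. Then $\omega_0\circ X$ is of class $C^3$ and independent of $\sigma$, so (A) holds. \qed

\end{document}
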